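\documentclass[a4paper,reqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.78}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\renewcommand{\P}{\mathrm P}
\newcommand{\E}{\mathrm E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}
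\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Percolation of Brownian Paths and Wiener Sausages:\\ Continuity and Sharpness of the Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Start independent Brownian motions from the points of a homogeneous Poisson process in $\R^d$, run them for time $t$, and thicken their paths by a radius $r\geq0$. Erhard, Mart\'inez and Poisat showed that this set has a percolation transition at a time $t_c$, and asked whether it percolates at $t_c$. We prove that it does not, in any dimension $d\geq2$. This includes unthickened paths in dimension three.\\
We also prove that connection probabilities decay exponentially for all $t<t_c$, that slabs percolate for all $t>t_c$, and that $t_c$ is continuous in the intensity and the radius.\\
At time zero the model is a Boolean model. We show that the spherical Boolean model does not percolate at its critical intensity, for every $d\geq2$ and every radius distribution with a finite moment of order $d$. The results at criticality use the recently proved gluing inequality of Kozma and Nitzan.
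\end{abstract}

\section{Introduction}

{\it Notation.} Throughout, $d\geq2$. We write $\cB(x,R)$ for the closed Euclidean ball with center $x$ and radius $R$, and $Q_z=z+[0,1]^d$ for $z\in\Z^d$. Under $\bbP^x$, the process $B$ is a Brownian motion started at $x$, and $g_u$ is the density of $B_u$ under $\bbP^0$. The range of a path $a$ over a time interval $I$ is $a_I$. Positive constants $c$ and $C$ may change from line to line.

\subsection{Overview}

Let $\lambda>0$ and $t,r\geq0$. Let $\mu_t=\int_{\R^d}\bbP^x\big((B_s)_{s\leq t}\in\cdot\big)\,\dd x$, and let $\omega$ be a Poisson process of paths with intensity $\lambda\mu_t$, under a probability measure $\P$. The \emph{occupied set} is
\[
\cO_{t,r}=\bigcup_{a\in\omega}\big(a_{[0,t]}+\cB(0,r)\big).
\]
Its connected components are called clusters, and it \emph{percolates} if one of them is unbounded. By ergodicity this has probability $0$ or $1$. Put
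\[
t_c=t_c(\lambda,r)=\inf\{t\geq0:\ \cO_{t,r}\text{ percolates}\}\in[0,\infty].
\]
For a probability measure $\rho$ on $(0,\infty)$, let $\lambda_c(\rho)$ be the critical intensity of the Boolean model of balls with radius distribution $\rho$. Thus $\lambda_c(\delta_r)$ is the critical intensity of $\cO_{0,r}$.

Erhard, Mart\'inez and Poisat \cite[Theorems 1.2 and 1.3]{EMP17} proved that $0<t_c<\infty$, and that the unbounded cluster is unique for $t>t_c$, provided that
\begin{equation}\label{eq:H}
d\in\{2,3\}\text{ and }r=0,\qquad\text{or}\qquad d\geq4,\ r>0\text{ and }\lambda<\lambda_c(\delta_r).
\end{equation}
They left open what happens at $t=t_c$, and singled this out as probably the hardest of their questions. We answer it, and we describe the phases on either side of $t_c$.

\subsection{Results}

\begin{theorem}{\rm\bf[No percolation at criticality]}\label{thm:crit}
The set of triples $(\lambda,t,r)$ for which $\cO_{t,r}$ percolates is relatively open in $(0,\infty)\times[0,\infty)^2$. Consequently, if $r=0$, or if $r>0$ and $\lambda\leq\lambda_c(\delta_r)$, then
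\[
\cO_{t,r}\text{ percolates if and only if }t>t_c.
\]
\end{theorem}

Call $(\lambda',t',r')$ \emph{smaller} than $(\lambda,t,r)$ if $0<\lambda'<\lambda$, $0<t'<t$, and either $0<r'<r$ or $r'=r=0$.

\begin{theorem}{\rm\bf[Percolation in slabs]}\label{thm:slab}
Suppose that $t>0$ and that the model percolates at $(\lambda,t,r)$. Then there are a smaller triple and $M<\infty$ such that, at the smaller triple, the union of the sausages that have diameter at most $M$ and lie in $\R^2\times[-M,M]^{d-2}$ percolates.
\end{theorem}

\begin{theorem}{\rm\bf[Exponential decay below $t_c$]}\label{thm:sub}
Let $\lambda>0$, $r\geq0$ and $t<t_c$. There are $c,C>0$ such that, for all $n\geq1$,
\[
\P\big(\text{a cluster of $\cO_{t,r}$ meets both $Q_0$ and $\partial\cB(0,n)$}\big)\leq Ce^{-cn}.
\]
\end{theorem}

\begin{theorem}{\rm\bf[The critical Boolean model]}\label{thm:bool}
If $\int x^d\rho(\dd x)<\infty$, then the Boolean model with radius distribution $\rho$ and intensity $\lambda_c(\rho)$ does not percolate.
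\end{theorem}

\begin{corollary}{\rm\bf[Continuity]}\label{cor:cont}
{\rm(a)} The map $t_c:(0,\infty)\times[0,\infty)\to[0,\infty]$ is continuous.\\
{\rm(b)} Under \eqref{eq:H}, the probability $\theta(t)$ that $Q_0$ meets an unbounded cluster is continuous in $t\in[0,\infty)$.
\end{corollary}

\subsection{Discussion}

{\it Earlier work and related models.} The order of $t_c$ as $r\downarrow0$ for $d\geq4$ was found by Erhard and Poisat \cite{EP16}. See \cite{BCLRZ25} for asymptotics of the threshold in a lattice analogue. We know of no earlier result on the Brownian model at $t_c$, or on exponential decay up to $t_c$.

For the Boolean model, Theorem \ref{thm:bool} was known in the plane \cite{ATT18}, and for a fixed radius in high dimension \cite{HHLM19}. An abstract planar criterion is given in \cite{Bal26}. Slab percolation above $\lambda_c$ is due to Tanemura \cite{Tan93} for a fixed radius, and to Dembin and Tassion \cite{DT26} under a finite moment of order $d$. The subcritical phase is studied in \cite{Zie18,DRT20,DT26}.

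Kozma and Nitzan \cite{KN24} reduced the absence of critical bond percolation on $\Z^d$ to an inequality on finite graphs. That inequality was proved in 2026 \cite{Led26,OAI26}; see \cite{BR26,Gou26} for expositions. We use its version for hypergraphs \cite{BL26,OAI26}, which is so far available in preprint form. It is stated as Theorem \ref{thm:KN} and is not reproved here. The application closest to ours is that of Pei \cite{Pei26} to long-range bond percolation on $\Z^d$.

\medskip\noindent
{\it Comments on the results.} The restriction on $\lambda$ in the second part of Theorem \ref{thm:crit} is necessary, since $\cO_{0,r}$ percolates when $\lambda>\lambda_c(\delta_r)$. The moment condition in Theorem \ref{thm:bool} is exactly the condition for $\lambda_c(\rho)>0$ \cite{Gou08}.

Corollary \ref{cor:cont}(a) shows that $t_c(\lambda,r)\to t_c(\lambda,0)$ as $r\downarrow0$, and that $t_c\to0$ as $\lambda\uparrow\lambda_c(\delta_r)$. In particular, at $\lambda=\lambda_c(\delta_r)$ there is no percolation at time zero, but there is percolation at every positive time.

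\medskip\noindent
{\it Open questions.} Our arguments give no rate of decay of connection probabilities at $t_c$. We also do not estimate the size of bounded clusters for $t>t_c$.

\medskip\noindent
{\it Sketch of the proofs.}
$\bullet$ We show that percolation implies a finite-volume condition, which survives a small decrease of the parameters and in turn implies percolation. The scheme is that of Grimmett and Marstrand \cite{GM90} and of \cite{KN24}. The exploration in Proposition \ref{prop:ren} is taken from \cite{OAI26}.

On a lattice one builds a \emph{seed}, that is, a set very likely to be connected far away, by opening a whole box. When $r=0$, no box can be filled, and points are polar. Our seeds are single Brownian paths of an unusual shape. A path that touches a given set is a seed with probability bounded below, whatever that set is. Lemma \ref{lem:palm} turns this into the statement that a cluster with many paths behaves like a seed.

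$\bullet$ At time zero a seed needs many balls. There we adapt the layer argument of \cite{KN24,OAI26}, measuring contacts by their total intensity as in \cite{Pei26}.

$\bullet$ Theorem \ref{thm:sub} follows the method of Duminil-Copin and Tassion \cite{DCT16} and does not use the gluing inequality. The additional work is to differentiate in time when $r>0$, and to control the unbounded size of pivotal paths.

\subsection{Outline of the paper}

Section \ref{sec:pre} contains the gluing and renormalization lemmas. Theorem \ref{thm:slab} is proved in Section \ref{sec:slab}, and Theorems \ref{thm:bool} and \ref{thm:crit} in Section \ref{sec:bool}. Sections \ref{sec:sub} and \ref{sec:cont} prove Theorem \ref{thm:sub} and Corollary \ref{cor:cont}. The appendix proves two estimates on Brownian motion.

\section{Preliminaries on Poisson processes of grains}\label{sec:pre}

\subsection{Chains and standard tools}

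A \emph{grain} is a sausage $a_{[0,t]}+\cB(0,r)$, which starts at $a_0$, or a ball of the Boolean model, which starts at its center. We use the same letter for a path and its grain. Almost surely each bounded set meets finitely many grains. So clusters correspond to components of the intersection graph of the grains, and a cluster is unbounded if and only if it has infinitely many grains.

For closed sets $A,A'$ and a family $\xi$ of grains, we write $A\lr A'$ in $\xi$ if $A\cap A'\neq\emptyset$, or if there is a chain $A,a_1,\dots,a_k,A'$ with $a_i\in\xi$ in which consecutive sets meet. The \emph{cluster of $A$} is the union of $A$ and all grains $a\in\xi$ with $A\lr a$. We write $A\lr\infty$ if $A$ meets an unbounded cluster.

We use the Mecke formula, Russo's formula and the FKG inequality for Poisson processes \cite[Chapters 4, 19 and 20]{LP17}. We also use the \emph{spatial Markov property}: given the cluster of a closed set, the grains disjoint from it form a Poisson process with the correspondingly restricted intensity.

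The measure $\mu_t$ is invariant under isometries of $\R^d$ and under time reversal. Restricting the paths to any time interval of length $u$ turns it into $\mu_u$. We couple all triples $(\lambda,t,r)$ monotonically, by running the paths forever and giving them uniform marks. For $t>0$ we have the following stability property.

\begin{itemize}
\item[(S)] Almost surely, whenever two grains meet, or a grain meets a given ball or cube, this remains so at all sufficiently close smaller triples.
\end{itemize}
For $r>0$, this holds because the positive level sets of the distance to a compact set are Lebesgue-null, so that tangencies do not occur. For $r=0$, it holds because the endpoint of a path has a density, while the other paths and the boundary of the ball or cube are Lebesgue-null. For the same reasons, (S) applies to a grain and an independent sausage started at $0$. The absence of tangencies also shows that using open sausages, as in \cite{EMP17}, makes no difference.

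\subsection{Gluing}

In percolation on a finite hypergraph, each hyperedge (a set of vertices) is open independently, with its own probability in $[0,1]$. An open hyperedge joins all its vertices.

\begin{theorem}[{\cite[Proposition 2.1]{OAI26}}]\label{thm:KN}
For every vertex $o$ and all vertex sets $A\neq\emptyset$ and $T$,
\[
\P(o\lr A,\ o\lr T)\geq\P(o\lr A)\min_{a\in A}\P(a\lr T).
\]
\end{theorem}

In this subsection, $\omega$ is a Poisson process of grains in a bounded region, with finite intensity measure $\nu$. Moreover, $\xi$ is a deterministic finite family of grains, and $O$ and $T$ are non-empty compact sets. Connections are in $\xi\cup\omega$.

\begin{lemma}\label{lem:glue}
Let $\xi_0\subseteq\xi$ and $u\geq0$, and suppose that $\P(a\nlr T)\leq u$ for all $a\in\xi_0$. Then
\[
\P(O\lr a\text{ for some }a\in\xi_0,\ O\nlr T)\leq u.
\]
\end{lemma}

\begin{proof}
We may assume $\xi_0\neq\emptyset$. For a compact set $a$, let $a^k$ be the set of closed dyadic cubes of side $2^{-k}$ that meet $a$. Take as vertices the cubes that meet a sufficiently large ball. Declare a hyperedge open if it equals $a^k$ for some $a\in\xi\cup\omega\cup\{O\}$. The hyperedges are independent, since $\omega$ is Poisson.

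Choose $o\in O^k$, and form $A$ by choosing one vertex in $a^k$ for each $a\in\xi_0$. Connections in the continuum imply connections in the hypergraph, so each vertex of $A$ fails to reach $T^k$ with probability at most $u$. Theorem \ref{thm:KN} gives $\P(o\lr A,\ o\nlr T^k)\leq u$.

Disjoint compact sets share no cube once $k$ is large, and $\omega$ is finite. Hence the event in the lemma implies $\{o\lr A,\ o\nlr T^k\}$ for all large $k$. Fatou's lemma completes the proof.
\end{proof}

In the next lemma, the well-connected grains are no longer assumed to be present.

\begin{lemma}\label{lem:palm}
Let $\delta\in(0,1)$ and $\cA=\{a:\P(a\nlr T)\leq\delta\}$. Let $\Gamma$ be a measurable set of grains, and suppose that for some $\alpha>0$ and all compact sets $X$,
\begin{equation}\label{eq:ratio}
\nu(a\in\cA:\ a\cap X\neq\emptyset)\geq\alpha\,\nu(a\in\Gamma:\ a\cap X\neq\emptyset).
\end{equation}
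Let $N$ be the number of grains of $\omega\cap\Gamma$ in the cluster of $O$. Then, for all $n>0$,
\[
\P(N\geq n,\ O\nlr T)\leq3\delta^{1/3}+\frac1{\alpha n}.
\]
\end{lemma}

\begin{proof}
Let $\omega_1=\omega\cap\cA$ and $\omega_2=\omega\setminus\cA$, which are independent. Let $X$ be the cluster of $O$ in $\xi\cup\omega_2$. Put
\[
\Sigma=\{a\in\cA:a\cap X\neq\emptyset\},\qquad M=\nu(\Sigma),\qquad K=|\omega_1\cap\Sigma|.
\]
Given $\omega_2$, the variable $K$ is Poisson with mean $M$.

\step{STEP 1. The case $K=0$.} Here $N$ equals the number $N_2$ of grains of $\omega_2\cap\Gamma$ in the cluster $X$. A grain added to $\omega_2$ joins this cluster if and only if it meets $X$, and adding it can only increase $M$. By the Mecke formula and \eqref{eq:ratio},
\[
\E[N;K=0]=\E[N_2e^{-M}]\leq\E\big[\nu(a\in\Gamma:a\cap X\neq\emptyset)\,e^{-M}\big]\leq\alpha^{-1}\E[Me^{-M}]\leq\alpha^{-1}.
\]
Thus $\P(N\geq n,\ K=0)\leq1/(\alpha n)$.

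\step{STEP 2. The case $K\geq1$.} Let $u=\delta^{1/3}$ and $f(a,\omega_1)=\P(a\nlr T\mid\omega_1)$. Call $a\in\omega_1$ \emph{good} if $f(a,\omega_1)\leq u$. Apply Lemma \ref{lem:glue} given $\omega_1$, with $\xi\cup\omega_1$ as the deterministic family. The probability that $O$ is connected to a good grain but not to $T$ is then at most $u$.

It remains to bound the probability that $K\geq1$ and no grain of $\omega_1\cap\Sigma$ is good. On this event,
\[
\sum_{a\in\omega_1\cap\Sigma}\frac{\one\{f(a,\omega_1)>u\}}{K}=1 .
\]
Adding $a$ to $\omega_1$ does not change $f(a,\omega_1)$. Moreover, $\P(f(a,\omega_1)>u)\leq\delta/u$ for $a\in\cA$. Given $\omega_2$ with $M>0$, the Mecke formula and the Cauchy--Schwarz inequality therefore bound our probability by
\[
\int_\Sigma\E\Big[\frac{\one\{f(a,\omega_1)>u\}}{K+1}\,\Big|\,\omega_2\Big]\nu(\dd a)\leq M\Big(\frac\delta u\Big)^{1/2}\Big(\frac2{M^2}\Big)^{1/2}=\sqrt2\,\delta^{1/3}.
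\]
We used $(K+1)^{-2}\leq2/((K+1)(K+2))$, and the last expression has conditional mean at most $2/M^2$. Adding the three bounds proves the lemma.
\end{proof}

\subsection{Renormalization}\label{sec:ren}

This subsection applies to the Brownian model and to the Boolean model of Theorem \ref{thm:bool}. Given scales $0<L\leq\ell$, call a grain \emph{short} if its diameter is at most $L$. Let $S_y=\cB(y,10\ell)$, and let $\omega_y$ be the family of short grains that start in $\cB(y,17\ell)$. We consider the following extension property.

\begin{itemize}
\item[$\mathsf E(\eps)$:] For all $y,y'$ with $|y-y'|\leq\ell$, every ball $O$ of radius $10\ell$, and every deterministic finite family $\xi$ of short grains starting outside $\cB(y,17\ell)$,
\[
\P\big(O\lr S_y\text{ and }O\nlr S_{y'}\text{ in }\xi\cup\omega_y\big)\leq\eps .
\]
\end{itemize}

\begin{proposition}\label{prop:ren}
There is a universal $\eps_0\in(0,1)$ such that, if $\mathsf E(\eps_0)$ holds, then the short grains starting in $\R^2\times[-20\ell,20\ell]^{d-2}$ percolate.
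\end{proposition}

\begin{proof}
Choose $\gamma>0$ such that $1-5\gamma$ exceeds the critical probability of site percolation on $\Z^2$, and put $\eps_0=\gamma^2/40$. For $v\in\Z^2\times\{0\}^{d-2}$, let $\omega^v$ be the family of short grains starting in the cube $40\ell v+[-20\ell,20\ell)^d$. Let $O=S_0$. For a deterministic family $\xi$, put
\[
\psi(\xi,v)=\P(O\lr S_{40\ell v}\text{ in }\xi\cup\omega^v).
\]
This is increasing in $\xi$.

We examine sites one at a time, starting with $0$. Each later site is the first unexamined neighbour of an accepted site, in a fixed order. To examine $v$ is to reveal $\omega^v$. If $\xi$ is the family revealed earlier, we \emph{accept} $v$ when
\begin{itemize}
\item[(i)] $O\lr S_{40\ell v}$ in $\xi\cup\omega^v$, and
\item[(ii)] $\psi(\xi\cup\omega^v,v')\geq1-\gamma$ for every unexamined neighbour $v'$ of $v$.
\end{itemize}
Let $\cF$ denote the past before $v$ is examined. Given $\cF$, the unexamined cubes carry independent Poisson processes with their original laws. Let $G$ be the event in (i). It is certain for $v=0$. For any other $v$, condition (ii) at an accepted neighbour and the monotonicity of $\psi$ give $\P(G^c\mid\cF)\leq\gamma$.

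Fix an unexamined neighbour $v'$, and let $H=\{O\lr S_{40\ell v'}\text{ in }\xi\cup\omega^v\cup\omega^{v'}\}$. Put $y_i=40\ell v+i\ell(v'-v)$ for $0\leq i\leq40$. Each ball $\cB(y_i,17\ell)$ lies in the union of the cubes of $v$ and $v'$. On $G\setminus H$ there is $i<40$ such that $O\lr S_{y_i}$ and $O\nlr S_{y_{i+1}}$ in $\xi\cup\omega^v\cup\omega^{v'}$. For each $i$, condition on the grains starting outside $\cB(y_i,17\ell)$ and apply $\mathsf E(\eps_0)$. This gives $\P(G\setminus H\mid\cF)\leq40\eps_0=\gamma^2$.

The event $G$ is determined by $\cF$ and $\omega^v$, and $\P(H\mid\cF,\omega^v)=\psi(\xi\cup\omega^v,v')$. By Markov's inequality, the conditional probability that $G$ holds and (ii) fails at $v'$ is at most $\gamma$. So $v$ is accepted with conditional probability at least $1-5\gamma$.

By \cite[Lemma 1]{GM90}, an exploration whose conditional acceptance probabilities are bounded below by a supercritical constant accepts infinitely many sites with positive probability. On that event $O$ is connected to infinitely many of the balls $S_{40\ell v}$, so one of the finitely many grains meeting $O$ lies in an unbounded cluster. Ergodicity under shifts along the slab gives probability one.
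\end{proof}

To check $\mathsf E(\eps)$ we define, for a compact set $A$ and a unit vector $e$,
\[
h_e(A)=\P\big(A\nlr\cB(4\ell e,\ell)\text{ in the family of short grains contained in }\cB(0,5\ell)\big).
\]
Fix unit vectors $e_1,\dots,e_{N_d}$ such that the balls $\cB(4e_i,1)$ cover $\partial\cB(0,4)$.

\begin{lemma}\label{lem:sqrt}
Let $\delta,\kappa\in(0,1)$ and $L=\kappa\ell$. For all large $\ell$, every compact $A\subseteq\cB(0,\ell)$ with $\P(A\nlr\infty)\leq\delta^{N_d}/3$ satisfies $\min_ih_{e_i}(A)<\delta$.
\end{lemma}

\begin{proof}
Let $D$ be the diameter of a typical grain. The expected number of grains that meet $\cB(0,4\ell)$ and are not short is at most $C\,\E[(\ell+D)^d;D>\kappa\ell]$. This tends to $0$, since $\E D^d<\infty$. If there is no such grain and $A\lr\infty$, then short grains contained in $\cB(0,5\ell)$ connect $A$ to $\partial\cB(0,4\ell)$. For large $\ell$, the FKG inequality thus gives $\prod_ih_{e_i}(A)\leq2\delta^{N_d}/3$.
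\end{proof}

We record two geometric facts in the setting of $\mathsf E(\eps)$.
\begin{itemize}
\item[(G1)] For each $x\in\cB(y,12\ell)$ there is a unit vector $e$ such that $\P(x+A\nlr S_{y'}\text{ in }\xi\cup\omega_y)\leq h_e(A)$ for all compact $A$.
\item[(G2)] If $O$ meets $\cB(y,11\ell)$, then $O\supseteq\cB(x,\ell/2)$ for some $x\in\cB(y,12\ell)$.
\end{itemize}
For (G1), let $e$ point from $x$ towards $y'$, with $e$ arbitrary if $x=y'$. Then $|x+4\ell e-y'|\leq9\ell$, so $\cB(x+4\ell e,\ell)\subseteq S_{y'}$. Also $\cB(x,5\ell)\subseteq\cB(y,17\ell)$. For (G2), move from a common point towards the center of $O$ by at most $\ell/2$.

\section{Theorem \ref{thm:slab}: percolation in slabs}\label{sec:slab}

Let $t>0$, and write $W_s=B_{[0,s]}+\cB(0,r)$. Our finite-volume condition, with parameters $\delta,p,L,\ell$, is
\begin{equation}\label{eq:crit}
\bbP^0\big(W_{t/2}\subseteq\cB(0,\ell/2),\ h_{e_1}(W_{t/2})<\delta\big)>p
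\qquad\text{and}\qquad
\bbP^0(\diam W_t>L/2)\leq p/8 .
\end{equation}
By rotation invariance, $e_1$ may be replaced here by any unit vector.

\begin{lemma}\label{lem:seed}
Suppose that the model percolates at $(\lambda,t,r)$. For every $\delta\in(0,1)$ there is $p\in(0,1)$ with the following property. For every $\kappa\in(0,1)$, condition \eqref{eq:crit} holds with $L=\kappa\ell$ for some $\ell$ and at some smaller triple.
\end{lemma}

\begin{lemma}\label{lem:ext}
Condition \eqref{eq:crit} implies $\mathsf E\big(3\delta^{1/3}+4L/(p\ell)\big)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:slab} subject to the two lemmas]
Apply Lemma \ref{lem:seed} with $\delta=(\eps_0/6)^3$, and then with $\kappa=p\eps_0/8$. By Lemma \ref{lem:ext}, $\mathsf E(\eps_0)$ holds at a smaller triple. Proposition \ref{prop:ren} gives the theorem with $M=21\ell$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:seed}}

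Put $s=t/2$. Let $U$ be the union of the unbounded clusters, and let $\widehat U=U+\cB(0,r)$. This set is closed, and a sausage meets $U$ if and only if its path visits $\widehat U$.

\step{STEP 1. Many short paths hit $\widehat U$.} Every grain of an unbounded cluster meets a cluster that is unbounded after that grain is removed. By the Mecke formula, $\mu_t(a\text{ visits }\widehat U)>0$ with positive probability, and hence almost surely by ergodicity. Fix such a $U$.

Splitting $[0,t]$ into eight intervals shows that $\mu_{s/4}(a\text{ visits }\widehat U)>0$. Since $g_{s/2}>0$, a Brownian motion started at $0$ visits $\widehat U$ during $[s/2,3s/4]$ with positive probability. The irregular points of a closed set form a polar set \cite[Chapter 8]{MP10}. So, by the strong Markov property, with positive probability there are infinitely many visits during $(s/2,s)$.

Cut $[s/2,s]$ into $k$ intervals of length $u=s/(2k)$, and let $V_k$ be the number of those during which $\widehat U$ is visited. Then $V_k\to\infty$ with positive probability, so $\bbE^0V_k\to\infty$. Let
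\[
q_k=\int g_s(x)\,\bbP^x\big(B_{[0,u]}\cap\widehat U\neq\emptyset\big)\,\dd x .
\]
Since $g_v\leq2^{d/2}g_s$ for $v\in[s/2,s]$, we obtain $kq_k\geq2^{-d/2}\,\bbE^0V_k\to\infty$.

\step{STEP 2. Seeds exist.} Define a law $\mathbb Q_k$ on paths of duration $s$ from $0$ as follows. The pieces on $[(2j-1)u,2ju]$, $1\leq j\leq k$, are independent Brownian motions with initial density $g_s$. The gaps are filled with Brownian bridges. This law is absolutely continuous with respect to Wiener measure, because under both laws the path consists of Brownian bridges between its positions at multiples of $u$.

For almost every $U$, the $\mathbb Q_k$-probability of missing $\widehat U$ is at most $(1-q_k)^k$, which tends to $0$. By dominated convergence and Fubini's theorem, the function $B\mapsto\P(W_s\nlr\infty)$ has $\mathbb Q_k$-mean tending to $0$. It is therefore at most $\delta^{N_d}/3$ on a set of positive Wiener measure. So there is $m<\infty$ such that
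\[
p_0=\bbP^0\big(W_s\subseteq\cB(0,m),\ \P(W_s\nlr\infty)\leq\delta^{N_d}/3\big)>0,
\]
where the inner probability refers to $\omega$ only.

\step{STEP 3. Passing to a finite volume and a smaller triple.} Put $p=p_0/(2N_d)$ and fix $\kappa$. By Lemma \ref{lem:sqrt} and rotation invariance, the first probability in \eqref{eq:crit} is at least $p_0/N_d$ for all large $\ell$. The second tends to $0$ as $\ell\to\infty$. Fix $\ell$ such that \eqref{eq:crit} holds at $(\lambda,t,r)$.

Now let smaller triples increase to $(\lambda,t,r)$. The second inequality in \eqref{eq:crit} persists by monotonicity, as do the constraints on diameters and on containment in balls. By (S), for almost every $B$, the values of $h_{e_1}(W_{t/2})$ at the smaller triples have upper limit at most the value at $(\lambda,t,r)$. By Fatou's lemma, the first inequality in \eqref{eq:crit} also holds eventually.\qed

\subsection{Proof of Lemma \ref{lem:ext}}

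Fix $y,y',O,\xi$ as in $\mathsf E(\eps)$, and put $T=S_{y'}$. Connections are in $\xi\cup\omega_y$. By \eqref{eq:crit} and (G1),
\begin{equation}\label{eq:good}
\bbP^x\big(W_{t/2}\subseteq\cB(x,\ell/2),\ \P(W_{t/2}\nlr T)\leq\delta\big)\geq p\qquad\text{for all }x\in\cB(y,12\ell).
\end{equation}
If $O$ meets $\cB(y,11\ell)$, then (G2) and \eqref{eq:good} give $\P(O\nlr T)\leq\delta$, and we are done. Assume that it does not.

Let $\nu$ be the intensity of $\omega_y$, and let $\Gamma$ be the set of short grains that meet $\cB(y,11\ell)$. A chain from $O$ to $S_y$ crosses an annulus of width $\ell$ that no grain of $\xi$ meets. It therefore contains at least $\ell/L$ grains of $\omega_y\cap\Gamma$. By Lemma \ref{lem:palm}, it suffices to prove \eqref{eq:ratio} with $\alpha=p/4$.

Given a compact set $X$, let $\widehat X=(X+\cB(0,r))\cap\cB(y,12\ell)$. Let $H$ be the set of paths that visit $\widehat X$, and let $\tau\leq\sigma$ be the times of the first and last visits. If a grain of $\Gamma$ meets $X$, its path is in $H$. Hence
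\[
\nu(a\in\Gamma:a\cap X\neq\emptyset)\leq\lambda\mu_t(H).
\]

Every path in $H$ has $\tau\leq t/2$ or $\sigma\geq t/2$. By time reversal, $\mu_t(H,\ \tau\leq t/2)\geq\mu_t(H)/2$. The strong Markov property at $\tau$ and \eqref{eq:good} then give
\[
\mu_t\big(a\in H:\ \P(a\nlr T)\leq\delta\big)\geq\frac p2\,\mu_t(H).
\]
If $a\in H$ is not short, then its sausage over $[\tau,t]$ or over $[0,\sigma]$ has diameter greater than $L/2$. By the strong Markov property, time reversal and \eqref{eq:crit},
\[
\mu_t(a\in H:\ a\text{ is not short})\leq\frac p4\,\mu_t(H).
\]
Finally, a short grain with path in $H$ meets $X$ and starts in $\cB(y,13\ell)$. Subtracting the last two bounds yields $\nu(a\in\cA:a\cap X\neq\emptyset)\geq\frac p4\lambda\mu_t(H)$, as required.\qed

\section{Theorems \ref{thm:crit} and \ref{thm:bool}: no percolation at criticality}\label{sec:bool}

\begin{lemma}\label{lem:bool}
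Suppose that $\int x^d\rho(\dd x)<\infty$ and that the Boolean model percolates at intensity $\lambda$. For every $\eps\in(0,1)$ there are scales $L\leq\ell$ for which $\mathsf E(\eps)$ holds.
\end{lemma}

We first deduce the two theorems.

\begin{proof}[Proof of Theorem \ref{thm:bool}]
We have $0<\lambda_c(\rho)<\infty$ \cite{Gou08,MR96}. If the model percolates at $\lambda$, choose scales for which $\mathsf E(\eps_0/2)$ holds. Replacing $\lambda$ by $\lambda'<\lambda$ changes the law of $\omega_y$ by at most $(\lambda-\lambda')\,\mathrm{vol}(\cB(0,17\ell))$ in total variation. So $\mathsf E(\eps_0)$ holds at some $\lambda'<\lambda$. By Proposition \ref{prop:ren}, $\lambda>\lambda_c(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Suppose that $(\lambda,t,r)$ percolates. If $t>0$, then Theorem \ref{thm:slab} and monotonicity show that all nearby triples percolate. If $t=0$, then $r>0$, and Theorem \ref{thm:bool} and scaling give $\lambda r^d>\lambda_c(\delta_1)$. This is an open condition, and it implies percolation at all times. This proves the first assertion.

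It follows that there is no percolation at $t_c$ if $0<t_c<\infty$. There is none at time zero if $r=0$, nor, by Theorem \ref{thm:bool}, if $\lambda\leq\lambda_c(\delta_r)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bool}]
{\bf STEP 1. Choice of constants.} Put $u=\eps/4$, $K_1=\log(4/\eps)$ and $\delta=u^2/(K_1+1)$. Choose an integer $m\geq d$ with $\P(\cB(0,m)\nlr\infty)\leq\delta^{N_d}/3$, and choose $r_0$ with $\rho([r_0,2r_0])>0$.

There is $c_1>0$ with the following property. Every compact convex set $A$ of diameter at most $6m$ that contains a ball of radius $m$ is covered, with probability at least $c_1$, by the grains that have center in $A$ and radius in $[r_0,2r_0]$. Indeed, $A$ is covered by boundedly many balls of radius $r_0/2$ centered in $A$. By convexity, each meets $A$ in a set of volume bounded below. It suffices that each of these sets contains the center of such a grain, and the FKG inequality applies.

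Put $K=(7m)^de^\lambda K_1/c_1$, $J=\lceil e^K/u\rceil$ and $L=\ell/(J+2)$. By Lemma \ref{lem:sqrt} and rotation invariance, we can fix $\ell\geq2m$ such that $L\geq4r_0$ and $h_e(\cB(0,m))<\delta$ for all $e$.

Fix $y,y',O,\xi$ as in $\mathsf E(\eps)$, and put $T=S_{y'}$. By (G1),
\begin{equation}\label{eq:ballseed}
\P(\cB(x,m)\nlr T)\leq\delta\qquad\text{for all }x\in\cB(y,12\ell).
\end{equation}
By (G2), we may therefore assume that $O$ does not meet $\cB(y,11\ell)$.

\step{STEP 2. A layer with many contacts.} For $1\leq j\leq J+1$, let $\Lambda_j=\cB(y,10\ell+jL)$, and let $\zeta_j$ consist of the grains of $\omega_y$ centered in $\Lambda_j$. These grains do not meet $O$. Let $X_j$ be the cluster of $O$ in $\xi\cup(\omega_y\setminus\zeta_j)$. Let $M_j$ be the total intensity of the short balls that are centered in $\Lambda_j$ and meet $X_j$.

For $j\leq J$, let $G_j$ be the event that one of the grains forming $X_j$ is centered in $\Lambda_{j+1}$. Then $\{O\lr S_y\}\subseteq G_j$: in a chain from $O$ to $S_y$, consider the predecessor of the first grain centered in $\Lambda_j$.

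Let $H_j$ be the event that a grain of $\zeta_j$ belongs to the full cluster of $O$. These events increase with $j$. If $G_j$ holds and no grain of $\zeta_j$ meets $X_j$, then $H_{j+1}\setminus H_j$ holds. Hence $\sum_{j\leq J}e^{-K}\P(G_j,\ M_j\leq K)\leq1$, and we can fix $j\leq J$ with
\begin{equation}\label{eq:layer}
\P(O\lr S_y,\ M_j\leq K)\leq u .
\end{equation}

\step{STEP 3. Attaching a seed.} For each $z$ such that $Q_z$ meets $\Lambda_j$, let $A_z=\Lambda_j\cap\cB(z,3m)$. This convex set contains $Q_z\cap\Lambda_j$ and some ball $\cB(x_z,m)$. Let $E_z$ be the event that $A_z$ is covered by grains of $\zeta_j$ centered in $A_z$. Put $f_z=\P(\cB(x_z,m)\nlr T\mid\zeta_j)$. This is a decreasing function of $\zeta_j$, and its mean is at most $\delta$ by \eqref{eq:ballseed}.

Condition on $\omega_y\setminus\zeta_j$, assume that $M_j>K$, and write $\P'$ for the conditional law. Let $F_z$ be the event that $E_z$ holds and that some grain of $\zeta_j$ centered in $Q_z$ meets $X_j$. On $F_z$ we have $O\lr\cB(x_z,m)$. If $M_{j,z}\leq\lambda$ is the contribution to $M_j$ of the centers in $Q_z$, the FKG inequality gives
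\[
\P'(F_z)\geq c_1(1-e^{-M_{j,z}})\geq c_1e^{-\lambda}M_{j,z}.
\]
Within one residue class modulo $7m$, the events $F_z$ are independent. By the choice of $K$, some class contains a set $Z$ with $K_1\leq\sum_{z\in Z}\P'(F_z)\leq K_1+1$. The probability that no $F_z$ with $z\in Z$ occurs is at most $e^{-K_1}=u$. Since $F_z$ is increasing, the FKG inequality also gives
\[
\sum_{z\in Z}\P'(F_z,\ f_z>u)\leq(K_1+1)\delta/u=u .
\]
Together with \eqref{eq:layer}, this shows that outside an event of probability $3u$, the connection $O\lr S_y$ implies that $O$ is connected to a member of
\[
\xi_0=\{\cB(x_z,m):\ E_z\text{ holds and }f_z\leq u\}.
\]

\step{STEP 4. Gluing.} The family $\xi_0$ is determined by $\zeta_j$. Its members are connected sets covered by grains of $\zeta_j$, so adding them to the configuration changes no connection. Apply Lemma \ref{lem:glue} given $\zeta_j$. The probability that $O$ is connected to a member of $\xi_0$ but not to $T$ is at most $u$. The total error is $4u=\eps$.
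\end{proof}

\section{Theorem \ref{thm:sub}: exponential decay}\label{sec:sub}

By monotonicity we may assume $t>0$. Let $T_n=\{x:|x|\geq n\}$, and let $w(a)$ be the number of cubes $Q_z$ that meet $a$. Note that $w(a)\leq C(1+\diam a)^d$.

\subsection{A finite-volume criterion}

Consider a Poisson process of sausages whose intensity $\nu$ is a finite positive combination of measures $\mu_s$. Call a measurable set $\cW$ of grains \emph{bounded} if its members lie in a common ball. Let $X$ be the cluster of $Q_0$ in $\omega\cap\cW$, and put
\[
\varphi(\cW)=\E\int_{\cW^c}w(a)\,\one\{a\cap X\neq\emptyset\}\,\nu(\dd a).
\]

\begin{lemma}\label{lem:phi}
If $\varphi(\cW)<1$ for some bounded $\cW$, then $\P(Q_0\lr T_n)$ decays exponentially in $n$.
\end{lemma}

\begin{proof}
Let $\pi(n)=\P(Q_0\lr T_n)$ for $n\in\R$. Choose $R$ such that $X\subseteq\cB(0,R)$ always holds, and let $n>R$. In a chain from $Q_0$ to $T_n$, let $a$ be the last grain that meets $X$. Then $a\notin\cW$, and grains disjoint from $X$ connect $a$ to $T_n$.

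The grain $a$ is covered by $w(a)$ cubes $Q_z$ with $|z|\leq D(a):=R+\diam a+\sqrt d$. The Mecke formula, the spatial Markov property and translation invariance give
\[
\pi(n)\leq\E\int_{\cW^c}w(a)\,\one\{a\cap X\neq\emptyset\}\,\pi(n-D(a))\,\nu(\dd a).
\]
Let $\varphi_\kappa$ be defined like $\varphi(\cW)$, with $w(a)e^{\kappa D(a)}$ in place of $w(a)$. Diameters have Gaussian tails, so dominated convergence gives $\varphi_\kappa<1$ for some $\kappa>0$. The finite numbers $A_N=\sup_{n\leq N}e^{\kappa n}\pi(n)$ satisfy $A_N\leq\max(e^{\kappa R},\varphi_\kappa A_N)$. Hence $A_N\leq e^{\kappa R}$ for all $N$.
\end{proof}

\subsection{The case $r>0$}

Fix $t<t'<t_c$. For $q\in[0,1]$, let $\P_q$ be the model with intensity $\nu_q=\lambda((1-q)\mu_t+q\mu_{t'})$, and define $\varphi_q$ accordingly. It lies between the models at times $t$ and $t'$. By Lemma \ref{lem:phi}, it suffices to derive a contradiction from the assumption that $\varphi_q(\cW)\geq1$ for all $q$ and all bounded $\cW$. The constants below are uniform in $q$, $n$ and the set $Y$.

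Let $f_n(q)=\P_q(Q_0\lr T_n)$. For a path $a$ of duration $t'$, let $a^-$ be its sausage up to time $t$. Russo's formula reads
\begin{equation}\label{eq:russo}
f_n'(q)=\lambda\,\E_q\Big[\mu_{t'}\big(a:\ Q_0\lr T_n\text{ in }\omega\cup\{a\}\text{ but not in }\omega\cup\{a^-\}\big)\Big].
\end{equation}
Put $b=\sqrt d+r+1$. Call a grain a \emph{plug} at $y\in\Z^d$ if it contains $Q_y$ and lies in $\cB(y,b)$. Since $r>0$, the plugs at $y$ have positive measure under both $\mu_t$ and $\mu_{t'}$.

Condition on the cluster $Y$ of $T_n$, and assume that $\dist(Q_0,Y)\geq3b$. Let $\Delta(x)=\dist(x,Y)$, and let $\cW$ be the bounded set of grains contained in $\{\Delta\geq3b\}$. By the spatial Markov property, the cluster $X$ of $Q_0$ in $\omega\cap\cW$ has the law used to define $\varphi_q(\cW)$. Write $\chi_z$ for the probability, under this law, that $X$ meets $Q_z$.

\step{STEP 1. Reduction to cubes near $Y$.} A grain outside $\cW$ that meets $Q_z$ has diameter at least $\Delta(z)-4b$. Therefore
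\[
1\leq\varphi_q(\cW)\leq C\sum_z\chi_z\,e^{-c\Delta(z)^2}.
\]
If $\Delta(z)\leq6b$, put $y(z)=z$. Otherwise, follow the segment from $z$ towards a nearest point of $Y$ until $\Delta=5b$, and let $Q_{y(z)}$ be a cube containing the endpoint. Then $\Delta(y(z))\leq6b$ and $|z-y(z)|\leq\Delta(z)+\sqrt d$.

The segment meets at most $C\Delta(z)$ cubes $Q_y$. They all have $\Delta(y)\geq4b$, so their plugs belong to $\cW$. If $X$ meets $Q_z$ and each of these cubes has a plug, then $X$ meets $Q_{y(z)}$. By the FKG inequality, $\chi_z\leq e^{C\Delta(z)}\chi_{y(z)}$. The Gaussian factor absorbs this exponential cost, and summing over $z$ gives
\begin{equation}\label{eq:near}
\sum_{y:\ \Delta(y)\leq6b}\chi_y\geq c .
\end{equation}

\step{STEP 2. Cubes near $Y$ produce pivotal paths.} Suppose that $X$ meets $Q_y$ and $\Delta(y)\leq6b$. Then $\Delta(y)\geq2b$, so a plug at $y$ meets $X$ and misses $Y$. Consider the paths $a$ such that $a^-$ is a plug at $y$ and the full sausage $a$ meets $Y$. They are counted in \eqref{eq:russo}. By the Markov property at time $t$, and since $r>0$, they have $\mu_{t'}$-measure at least $c$.

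Each path arises in this way for boundedly many $y$. So \eqref{eq:russo} and \eqref{eq:near} give
\[
f_n'(q)\geq c\,\P_q\big(\dist(Q_0,Y)\geq3b\big)\geq c\,\P_1\big(\cB(0,4b)\nlr T_n\big).
\]
There is no percolation at $t'$, so the last probability tends to $1$. Integrating over $q$ gives $\liminf_nf_n(1)>0$, which is a contradiction.\qed

\subsection{The case $r=0$}

We now identify a grain with its path. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:BM}
Let $s,v,\eta>0$. There is $C<\infty$ such that, for all closed sets $X,Y$ and all $z\in\R^d$,
\begin{align}
\bbP^z(B_{[0,2s]}\cap Y\neq\emptyset)&\leq\eta/2+C\,\bbP^z(B_{[0,s]}\cap Y\neq\emptyset),\label{eq:BMa}\\
\int w(a)\,\one\{a\text{ meets $X$ and $Y$}\}\,\mu_v(\dd a)&\leq C\,\mu_{v+s}(a\text{ meets $X$ and $Y$}).\label{eq:BMb}
\end{align}
\end{lemma}

By Brownian scaling, the model with intensity $\beta$ and time $t'$ is a dilate of the model with intensity $\lambda$ and time $t'(\beta/\lambda)^{2/d}$. Since $t<t_c$, we can therefore choose $t'=t+2s>t$ and $\lambda<\lambda_1<\lambda_2$ such that there is no percolation at $(\lambda_2,t',0)$. Put $\eta=1-\lambda/\lambda_1$. Let $\varphi$ refer to $\nu=\lambda\mu_t$. By Lemma \ref{lem:phi}, it suffices to derive a contradiction from the assumption that $\varphi(\cW)\geq1$ for all bounded $\cW$.

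For $\beta\in[\lambda_1,\lambda_2]$, let $f_n(\beta)$ be the probability that $Q_0\lr T_n$ at $(\beta,t',0)$. Let $X'$ and $Y$ be the clusters of $Q_0$ and $T_n$ in that model. Russo's formula reads
\[
f_n'(\beta)=\E\big[\one\{Q_0\cap Y=\emptyset\}\,\mu_{t'}(a\text{ meets $X'$ and $Y$})\big].
\]
Condition on $Y$, and assume that $Q_0\cap Y=\emptyset$. Let $\cW$ be the bounded set of paths $a$ of duration $t$ that avoid $Y$ and satisfy $\bbP^{a_t}(B_{[0,2s]}\cap Y\neq\emptyset)\leq\eta$.

Take the paths of $\omega$ that avoid $Y$, and stop them at time $t$. They form a Poisson process whose intensity on $\cW$ is at least $\beta(1-\eta)\mu_t\geq\lambda\mu_t$. So, given $Y$, the cluster $X'$ stochastically dominates the cluster $X$ used to define $\varphi(\cW)$.

A path $a\notin\cW$ either meets $Y$ or, by \eqref{eq:BMa}, satisfies $\bbP^{a_t}(B_{[0,s]}\cap Y\neq\emptyset)\geq c$. Prolong it for time $s$, and then apply \eqref{eq:BMb} with $v=t+s$. With $Y$ fixed, we obtain
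\[
1\leq\varphi(\cW)\leq C\,\E\int w(a)\,\one\{a\text{ meets $X$ and $Y$}\}\,\mu_{t+s}(\dd a)\leq C\,\E\big[\mu_{t'}(a\text{ meets $X$ and $Y$})\big].
\]
It follows that $f_n'\geq c(1-f_n)$ on $[\lambda_1,\lambda_2]$, with $c$ independent of $n$. Hence $\liminf_nf_n(\lambda_2)>0$, which contradicts the choice of $\lambda_2$ and $t'$.\qed

\section{Proof of Corollary \ref{cor:cont}}\label{sec:cont}

For fixed $n$, the probability $\P(Q_0\lr T_n)$ is upper semicontinuous in $(\lambda,t,r)$. Indeed, finitely many grains are involved, and disjoint compact sets stay disjoint under small enlargements.

\medskip\noindent
(a) Theorem \ref{thm:crit} shows that $t_c$ is upper semicontinuous. For the other direction, let $0<t<t_c(\lambda,r)$, and let $\cW_n$ be the set of grains contained in $\cB(0,n)$. A grain outside $\cW_n$ that meets $X$ either has diameter at least $n/2$ or meets $X$ in $T_{n/2}$. Therefore
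\[
\varphi(\cW_n)\leq Cn^d\big(\P(Q_0\lr T_{n/2})+e^{-cn^2}\big),
\]
with constants that are locally uniform in the parameters. By Theorem \ref{thm:sub}, the right-hand side is less than $1$ for some $n$. By upper semicontinuity, it remains so at all nearby triples. Lemma \ref{lem:phi} then gives $t_c(\lambda',r')\geq t$ for $(\lambda',r')$ near $(\lambda,r)$.

\medskip\noindent
(b) The function $\theta=\inf_n\P(Q_0\lr T_n)$ is non-decreasing and upper semicontinuous, hence right-continuous. It vanishes on $[0,t_c]$ by Theorem \ref{thm:crit}. For left-continuity at $t>t_c$ we use the argument of \cite{BK84}. Fix $t_0\in(t_c,t)$, and suppose that $Q_0\lr\infty$ at time $t$. The unbounded cluster is unique \cite{EMP17}, so a finite chain joins $Q_0$ to a grain whose cluster is already unbounded at time $t_0$. By (S), this chain almost surely exists at some earlier time. Hence $\theta(t-)=\theta(t)$.\qed

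\appendix
\section{Proof of Lemma \ref{lem:BM}}

We prove \eqref{eq:BMa} and, for $0<v'\leq v$, the pointwise bound
\begin{equation}\label{eq:point}
\bbE^z\big[w(B_{[0,v']});\ B_{[0,v']}\cap Y\neq\emptyset\big]\leq C\,\bbP^z(B_{[0,v'+s]}\cap Y\neq\emptyset).
\end{equation}
A closed set is the decreasing intersection of its open $\eps$-neighbourhoods, so it suffices to prove both for open $Y$. A visit to an open set is detected on a sufficiently fine finite grid of times.

\step{STEP 1. Last-exit formula.} Let $I$ be a finite set of positive times. For $u\in I$, put
\[
k_u(y)=\one_Y(y)\,\bbP^y(B_{u'-u}\notin Y\text{ for all }u'\in I\text{ with }u'>u).
\]
For $\vartheta\geq0$, let $H_\vartheta$ be the event that $B_{\vartheta+u}\in Y$ for some $u\in I$. Decomposing according to the last such $u$ gives
\begin{equation}\label{eq:last}
\bbP^z(H_\vartheta)=\sum_{u\in I}\int g_{\vartheta+u}(y-z)\,k_u(y)\,\dd y .
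\end{equation}

\step{STEP 2. Proof of \eqref{eq:BMa}.} Choose $R$ such that $B$ leaves the open ball of radius $R$ around $z$ before time $2s$ with probability at most $\eta/2$. At this cost we may replace $Y$ by its intersection with that ball.

For $|x|\leq R$, $u\in(0,s/2]$ and $\vartheta\in\{s,3s/2\}$, we have $g_{\vartheta+u}(x)\leq Cg_{s/2+u}(x)$. Apply \eqref{eq:last} with $I\subseteq(0,s/2]$, and refine the grid. The probability of a visit during $[s,3s/2]$, and that of a visit during $[3s/2,2s]$, are each at most $C$ times the probability of a visit during $[s/2,s]$. This proves \eqref{eq:BMa}.

\step{STEP 3. Proof of \eqref{eq:point}.} Let $I\subseteq(0,v']$. On $H_0$, let $\tau\leq\sigma$ be the first and last times of $I$ at which $B$ is in $Y$. Then
\[
w(B_{[0,v']})\leq w(B_{[0,\sigma]})+w(B_{[\tau,v']}).
\]
By the Markov property at $\tau$, the second term contributes at most $C\,\bbP^z(H_0)$. Given $\sigma=u$ and $B_\sigma=y$, the path up to time $\sigma$ is a Brownian bridge, on which $w$ has mean at most $C(1+|y-z|)^d$. Moreover,
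\[
(1+|x|)^dg_u(x)\leq C\big(g_u(x)+g_{u+s}(x)\big)\qquad(x\in\R^d,\ 0<u\leq v).
\]
This is clear for $|x|\leq1$. For $|x|>1$, it follows from $g_u(x)/g_{u+s}(x)\leq Cu^{-d/2}e^{-c|x|^2/u}$. By \eqref{eq:last}, the first term therefore contributes at most $C(\bbP^z(H_0)+\bbP^z(H_s))$. Refining the grid proves \eqref{eq:point}.

\step{STEP 4. Proof of \eqref{eq:BMb}.} Let $X$ and $Y$ be closed. For a path of duration $v$ that meets both, let $\tau_X,\tau_Y$ be the times of the first visits and $\sigma_X,\sigma_Y$ those of the last visits. Either $\tau_X\leq\sigma_Y$ or $\tau_Y\leq\sigma_X$, and by symmetry it suffices to treat the first case. In that case
\[
w(a)\leq w(a_{[\tau_X,v]})+w(a_{[0,\sigma_Y]}).
\]
The strong Markov property at $\tau_X$ and \eqref{eq:point} bound the integral of the first term by $C\mu_{v+s}(a\text{ meets $X$ and $Y$})$. Time reversal turns the second term into the first, with $X$ and $Y$ exchanged.\qed

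\end{document}
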